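\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
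\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bD}{\overline{\Delta}}

\begin{document}

\title[Base loci and birational models of Hilbert schemes]{Base loci and birational models of Hilbert schemes of points on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective surface. We prove that the stable base locus of a Bayer--Macr\`i divisor on the Hilbert scheme $X^{[n]}$ is the locus of Bridgeland unstable ideal sheaves, for all walls in a slice outside an interval whose length is independent of $n$. We then show that wall-crossing runs the minimal model program for $X^{[n]}$ down to an explicit threshold of order $\sqrt n$. In Picard rank one the threshold is sharp up to an additive constant. Past it there are chambers whose moduli spaces are reducible and do not occur in any minimal model program; this happens for very general surfaces of degree at least $6$ in $\PP^3$. The descriptions of base loci and ample models also hold for moduli spaces of sheaves of any rank with large discriminant.
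\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A big divisor on a projective variety has a stable base locus and, if its section ring is finitely generated, an ample model. The way these vary with the divisor describes the minimal model program for the variety. In this paper we study both for the Hilbert scheme $X^{[n]}$ of points on a smooth projective surface $X$ over $\C$, far outside the nef cone.

For $X=\PP^2$, Arcara, Bertram, Coskun and Huizenga \cite{ABCH} conjectured that the answer is given by Bridgeland stability. Their picture has two parts, and both make sense on any surface. The stable base loci should be the loci of destabilized ideal sheaves, and the models should be moduli spaces of Bridgeland semistable objects. On an arbitrary surface, Bolognese, Huizenga, Lin, Riedl, Schmidt, Woolf and Zhao \cite{BHL} found the first wall in a slice for $n\gg0$, and showed that it gives a boundary of the nef cone. The obstacle to going further is that the later moduli spaces parameterize complexes with obstructed deformations. They might be singular or reducible, and might contain new divisors.

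Fix an ample divisor $H$ with $H^2=d$. The semicircular numerical walls for $X^{[n]}$ on the Gieseker side of the $(H,0)$-slice are indexed by their centers $(-t,0)$, where $t>\sqrt{2n/d}$. Let $\sigma_t$ be the stability condition at the top of such a semicircle. Its Bayer--Macr\`i divisor is
\[
\ell_t=\frac12K_X^{[n]}+tH^{[n]}-\frac12B,
\]
where $B$ is the divisor of nonreduced schemes. The first wall occurs at a value of $t$ which grows linearly with $n$. The following special case of our first theorem covers all the remaining walls except those in an interval of bounded length.

\begin{theorem}\label{thm:introBase}
Let $(X,H)$ be a smooth polarized surface. There is a constant $C$ such that, for every $n$ and every rational $t\geq\sqrt{2n/d}+C$, the divisor $\ell_t$ is big and its stable base locus is
\[
\{Z\in X^{[n]}: I_Z\text{ is not $\sigma_t$-semistable}\}.
\]
\end{theorem}

The second part of the picture depends on the curves of low degree on $X$. Define
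\begin{equation}\label{eq:lambda}
\lambda=\max\left\{1,\ \sup_Y\frac{H^2\,(K_X\cdot Y)}{(H\cdot Y)^2}\right\},
\qquad \kappa=\frac{\lambda+1}{2\sqrt\lambda}\geq1,
\end{equation}
where $Y$ runs over the integral curves in $X$. These numbers are finite. Write $M_t$ for the moduli space of $\sigma_t$-semistable objects with Chern character $(1,0,-n)$ and trivial determinant.

\begin{theorem}\label{thm:introMMP}
There is a constant $C$ such that, for every $n$ and every rational $t\geq\kappa\sqrt{2n/d}+C$, the space $M_t$ is a normal projective variety and
\[
M_t\cong\Proj\bigoplus_{k\geq0}H^0(X^{[n]},k\ell_t).
\]
If $t$ is not a wall, then $M_t$ is a locally factorial local complete intersection, isomorphic to $X^{[n]}$ in codimension one. Crossing any wall in this range is a flip.
\end{theorem}

If $\lambda=1$, the two theorems have the same range. This is the case whenever $-K_X$ is nef, and also for a very general quintic surface. In general the factor $\kappa$ cannot be improved. Suppose that $\Pic X=\Z H$, that $K_X=kH$, and that $aH$ is the smallest effective class. Then $\lambda=\max\{1,k/a\}$.

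\begin{theorem}\label{thm:introFail}
Suppose $\Pic X=\Z H$ and $k>a$. There is a constant $C$ with the following property. Let $t\in\frac a2+\frac1{ad}\Z$ satisfy
\[
\sqrt{2n/d}+C\leq t\leq\kappa\sqrt{2n/d}-\frac a2,
\]
and let $t_-$ be slightly smaller than $t$. Then $M_{t_-}$ has a component of dimension greater than $2n$. Moreover, the normalization of the component birational to $X^{[n]}$ contains a divisor which is exceptional over $X^{[n]}$. In particular, the birational map to it from $X^{[n]}$ is neither a sequence of steps of a minimal model program nor the map to an ample model.
\end{theorem}

Thus on a very general surface of degree $d\geq6$ in $\PP^3$, the two parts of the picture separate: there is a range of $t$ of length proportional to $\sqrt n$ in which wall-crossing still computes the base loci but repeatedly fails to compute the models. We do not determine the ample models in that range, and we make no claim for $t<\sqrt{2n/d}+C$.

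The descriptions of base loci and ample models hold in every slice and in every rank; see Theorem \ref{thm:main}. The main step is a dimension estimate for the semistable objects which are not slope stable sheaves. We find that the only serious source of excess dimension is torsion which needs many generators along a curve of low degree. Above the threshold $\kappa$ there is not enough such torsion to matter. Below it there can be, but none appears near the object obtained by splitting a destabilizing sequence of a sheaf. The moduli stack is therefore normal at that object, and this is enough to compute base loci.

The correspondence has been established before for special surfaces. For $\PP^2$ see \cite{ABCH}, \cite{BMW}, \cite{CH14} and \cite{LZ}; for K3 surfaces \cite{BM2}; for abelian surfaces \cite{Yos}; and for Enriques surfaces \cite{NY}. Examples on other rational surfaces are in \cite{BC}, and the Hilbert scheme of the blown-up affine plane is treated in \cite{CGOT}. On arbitrary surfaces, the closest results are those on the first wall in \cite{BHL} and, in higher rank, \cite{CH18}. Rezaee \cite{Rez} showed that the correspondence fails for curves in $\PP^3$, and reducible moduli spaces with the class of a point on a surface appear in \cite{Vil}. We rely on the asymptotic theorems of Gieseker--Li \cite{GL} and O'Grady \cite{OG}, and on the recent proof that the Bayer--Macr\`i divisor is ample on the Bridgeland moduli space itself \cite{MY}, \cite{NTT}.

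\section{Preliminaries}\label{sec:prelim}

We fix a smooth projective surface $X$ over $\C$, an ample divisor $H$ with $H^2=d$, a $\Q$-divisor $D$, an integer $r\geq1$ and a line bundle $\Lambda$. The letter $\bv$ denotes the Chern character of a torsion-free sheaf of rank $r$ and determinant $\Lambda$, so only $\ch_2(\bv)$ varies. We write $c$ for positive constants which depend only on the fixed data and may change from line to line. All dimensions of families of objects are dimensions of stacks.

\subsection{Moduli spaces of sheaves}
Put $\ch^D=e^{-D}\ch$. The slope and discriminant of a class of nonzero rank are
\[
\mu_{H,D}=\frac{H\cdot\ch_1^D}{d\rk},\qquad
\Delta_{H,D}=\frac12\mu_{H,D}^2-\frac{\ch_2^D}{d\rk}.
\]
Torsion sheaves have slope $+\infty$. We abbreviate $\mu=\mu_{H,D}(\bv)$ and $\Delta=\Delta_{H,D}(\bv)$. Let $\fG$ be the stack of $(H,D-\frac12K_X)$-twisted Gieseker semistable sheaves with character $\bv$ and determinant $\Lambda$, and let $M(\bv)$ be its projective moduli space. If $\bv=(1,0,-n)$ and $\Lambda=\OO_X$, then $M(\bv)=X^{[n]}$, and $\Delta-n/d$ is a nonnegative constant which vanishes for $D=0$. Tensoring by $\Lambda^{-1}$ and changing $D$ reduces every rank one case to this one. Put
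\[
\delta=-\chi(\bv,\bv)+\chi(\OO_X)-1.
\]

\begin{theorem}[{\cite{Fog}, \cite{GL}, \cite{OG}; see \cite[Theorems 9.3.3 and 9.4.3]{HL}}]\label{thm:OG}
If $r=1$ or $\Delta\gg0$, the stack of slope stable sheaves with character $\bv$ and determinant $\Lambda$ is irreducible and normal of dimension $\delta$. It is smooth if $r=1$.
\end{theorem}

Langer's form of the Le Potier--Simpson estimate \cite[Theorem 3.3]{Langer} implies that a slope semistable torsion-free sheaf $G$ of slope at most that of $K_X$ has $h^0(G)\leq c\rk(G)(1+\log\rk G)^2$. We apply this to $\sHom(G,G'\otimes K_X)$. If $G,G'$ are slope semistable of ranks at most $R$ and $\mu_{H,D}(G)\geq\mu_{H,D}(G')$, Serre duality gives
\begin{equation}\label{eq:ext2}
\ext^2(G',G)\leq cR\,\rk(G)\rk(G').
\end{equation}

\subsection{Bridgeland stability conditions}
For $\beta\in\R$, let $\cA_\beta$ consist of the complexes $E$ with cohomology in degrees $-1$ and $0$ such that the Harder--Narasimhan slopes of $\cH^{-1}(E)$ are at most $\beta$ and those of $\cH^0(E)$ are greater than $\beta$. For $\alpha>0$, the heart $\cA_\beta$ and the central charge
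\[
Z_{\beta,\alpha}=-\ch_2^{D+\beta H}+\frac{\alpha^2d}2\rk+\,iH\cdot\ch_1^{D+\beta H}
\]
define a stability condition $\sigma_{\beta,\alpha}$ \cite{Bri}, \cite{AB}. These form the $(H,D)$-slice. For $t>\sqrt{2\Delta}$ we put
\[
s=\mu-t,\qquad\rho=\sqrt{t^2-2\Delta},\qquad\sigma_t=\sigma_{s,\rho},\qquad\theta_t=-\operatorname{Re}Z_{s,\rho}.
\]
Thus $\sigma_t$ is the top of the numerical wall for $\bv$ with center $(s,0)$ and radius $\rho$. We have $\theta_t(\bv)=0$, and
\begin{equation}\label{eq:theta}
\theta_t(\bw)=\ch_2^D(\bw)-\frac{\rk\bw}r\ch_2^D(\bv)+(t-\mu)\bigl(H\cdot\ch_1^D(\bw)-\mu d\rk\bw\bigr)
\end{equation}
is an affine function of $t$. We use the following standard facts; see \cite{Mac}, \cite{MS} and, for the last, \cite[Lemma 2.1]{MY}.

\begin{enumerate}
\item[(W1)] An object $E\in\cA_s$ with $\theta_t(E)=0$ is $\sigma_t$-semistable if and only if $\theta_t(A)\leq0$ for all subobjects $A$. Such objects form an abelian category $\cP_t$ of finite length. They are semistable along the whole semicircle. Hence the slopes of $\cH^{-1}(E)$ are at most $s-\rho$, and the slopes of $\cH^0(E)$ are at least $s+\rho$.
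\item[(W2)] For $t\gg0$, the $\sigma_t$-semistable objects of class $\bv$ are the twisted Gieseker semistable sheaves.
\item[(W3)] Actual walls are locally finite. For $t'$ near $t$, the $\sigma_{t'}$-semistable objects of class $\bv$ are the $E\in\cP_t$ of that class with $\theta_{t'}(A)\leq0$ for all subobjects $A\subset E$ in $\cP_t$.
\end{enumerate}

From now on $t$ is rational. Let $\fM_t$ be the stack of objects of $\cP_t$ with character $\bv$ and determinant $\Lambda$. It is of finite type, satisfies semistable reduction, and has a proper good moduli space $M_t$ whose points are $S$-equivalence classes \cite{AP}, \cite{AHLH}, \cite{BLM}.

\begin{lemma}\label{lem:deform}
Suppose $2\rho>H\cdot K_X/d$. The base of a miniversal deformation of $E\in\fM_t$ is cut out by some number $m$ of equations in a smooth germ of dimension $\delta+\hom(E,E)+m$. In particular, each component of $\fM_t$ has dimension at least $\delta$, and an open substack of dimension $\delta$ is a local complete intersection.
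\end{lemma}
\begin{proof}
Since $r\neq0$, deformations and obstructions with fixed determinant are given by the trace-free parts of $\Ext^1(E,E)$ and $\Ext^2(E,E)$ \cite{HT}, \cite{STV}. It remains to see that $\Ext^i(E,E)=0$ for $i\notin\{0,1,2\}$. Only $i=3$ needs comment. This group is dual to $\Hom(\cH^0(E),\cH^{-1}(E)\otimes K_X)$, which vanishes by (W1).
\end{proof}

\subsection{Determinant bundles}
Choose classes $u_t\in K_0(X)_\Q$, affine in $t$, such that $\chi(u_t\cdot\bw)=\theta_t(\bw)$ for all $\bw$. They have rank $1$, and we may take $\det u_t=\frac12K_X-D-sH$. A family $\cE$ of complexes of class $\bv$ over a base $S$ determines the $\Q$-line bundle
\[
\ell_t=\bigl(\det Rp_{S*}(\cE\otimes u_t)\bigr)^{-1}.
\]
This defines $\ell_t$ on all the stacks that we consider. On $\fM_t$ it is a positive multiple of the Bayer--Macr\`i divisor \cite{BM1}.

\begin{theorem}[{Mizuno--Yoshida \cite[Theorem A]{MY}; see also \cite{NTT}}]\label{thm:ample}
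A positive multiple of $\ell_t$ descends to an ample line bundle on $M_t$.
\end{theorem}

By (W2) and linearity, every $\ell_t$ descends to a $\Q$-line bundle on $M(\bv)$, which is ample for $t\gg0$. On $X^{[n]}$ it is
\begin{equation}\label{eq:class}
\ell_t=\left(\tfrac12K_X-D+(t-\mu)H\right)^{[n]}-\tfrac12B,
\end{equation}
as in \cite{BHL}. Here $L^{[n]}$ is the pullback of the divisor induced by $L$ on the symmetric product. When we discuss sections of $k\ell_t$, the integer $k>0$ is always sufficiently divisible.

\section{Dimensions of families of semistable objects}\label{sec:dim}

We will impose one of the conditions
\begin{align}
t&\geq\sqrt{2\Delta}+C,\tag{A}\label{A}\\
t&\geq\kappa\sqrt{2\Delta}+C.\tag{B}\label{B}
\end{align}
In both cases we also assume $\Delta\geq C$ if $r\geq2$. The constant $C$ will depend only on the fixed data, and will be large compared with the constants $c$.

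\begin{definition}
Let $\fU_t\subset\fM_t$ consist of the objects $E$ such that the fibers of $\cH^0(E)$ have dimension at most $2rt/\rho$ outside a finite subset of $X$.
\end{definition}

The formation of $\cH^0$ commutes with base change, so $\fU_t$ is open by semicontinuity. It contains every torsion-free sheaf in $\fM_t$. The goal of this section is the following result.

\begin{theorem}\label{thm:normal}
Let $C$ be sufficiently large. Under \eqref{A}, the complement of the slope stable sheaves in $\fU_t$ has dimension at most $\delta-4$. If $\fU_t$ is nonempty, it is an irreducible normal local complete intersection of dimension $\delta$. Under \eqref{B}, the same statements hold for $\fM_t$.
\end{theorem}

Rescaling $H$ by a positive real number preserves $\lambda$, the stability conditions and the ratio $t/\rho$, and it multiplies $t$, $\rho$ and $\sqrt{2\Delta}$ by a common factor. In this section only, we rescale so that $H^2=1$.

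\subsection{Sheaves on a multiple curve}
Dimension bounds for sheaves on nonreduced curves were obtained by Yuan \cite{Yuan}. We need a bound which keeps track of the generic stalk, and we give a proof. The use of isotropy goes back to Laumon's work on the global nilpotent cone \cite{Laumon}.

\begin{lemma}\label{lem:multiple}
Let $Y\subset X$ be an integral curve, and let $a_1,\dots,a_g$ be positive integers. Put $m=\sum a_i$ and $e=\sum_{i,j}\min\{a_i,a_j\}$. The pure sheaves supported on $Y$ with the same generic stalk as $\bigoplus\OO_{a_iY}$ form a family of dimension at most
\[
\tfrac12\bigl(m^2Y^2+e\,K_X\cdot Y\bigr).
\]
\end{lemma}
\begin{proof}
Let $T$ be such a sheaf, and let $W$ be the largest zero-dimensional subsheaf of $\sExt^1(T,T)$. Since $T$ has a locally free resolution of length one, the self-dual complex $R\sHom(T,T)$ has cohomology in degrees $0$ and $1$. Self-duality gives $\sEnd\,T\cong\sExt^1(\sExt^1(T,T)/W,\OO_X)$. Both $\sEnd\,T$ and $\sExt^1(T,T)$ have first Chern class $eY$, so
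\[
\chi(\sEnd\,T)=-\chi(\sExt^1(T,T)/W)-e\,K_X\cdot Y.
\]
Together with $\chi(T,T)=-m^2Y^2$, this yields
\[
-\chi(\sEnd\,T)+\tfrac12h^0(W)=\tfrac12\bigl(m^2Y^2+e\,K_X\cdot Y\bigr).
\]
Let $\cZ$ be an integral locally closed substack parameterizing such sheaves. The kernel of $\Ext^1(T,T)\to H^0(\sExt^1(T,T))$ is $H^1(\sEnd\,T)$. It is therefore enough to show that, for general $T\in\cZ$, the image of the tangent space of $\cZ$ under this map has dimension at most $\frac12h^0(W)$.

For a sufficiently ample $L$, there is an exact sequence
\[
0\to T\to T_0\to Q\to0,\qquad T_0=\bigoplus\OO_{a_iY}\otimes L,
\]
with $Q$ of finite length. Multiply the embedding by a section of an ample line bundle which is nonzero on $Y$ and annihilates the zero-dimensional part of $\sExt^1(T_0,T)$, and change $L$ accordingly. The map $\sExt^1(T_0,T)\to\sExt^1(T,T)$ then kills that part. As it is generically an isomorphism, its image is pure. Hence
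\begin{equation}\label{eq:inject}
W\to\sExt^2(Q,T)\quad\text{is injective.}
\end{equation}
Carry out this construction at the geometric generic point of a chart of $\cZ$ and spread it out. We obtain a smooth variety $S$, smooth over $\cZ$, and a family of quotients $T_0\to Q$ over $S$ satisfying \eqref{eq:inject}.

Fix a general point of $S$, and let $\epsilon\in\Ext^1(Q,T)$ be the extension class. A tangent vector to $S$ gives an element $x\in\Hom(T,Q)$. Up to sign, the Kodaira--Spencer classes of $T$ and $Q$ are $\epsilon x$ and $x\epsilon$. For every $x\in\Hom(T,Q)$, the image $[\epsilon x]$ of $\epsilon x$ in $H^0(\sExt^1(T,T))$ is supported on the support of $Q$, so it lies in $H^0(W)$. Trivialize $K_X$ near this support and define the skew-symmetric form
\[
\omega(x,y)=\tr(x\epsilon y\epsilon)\in\C
\]
on $\Hom(T,Q)$. By Serre duality, $y$ is in its kernel exactly when $\epsilon y\epsilon$ vanishes in $\Ext^2(Q,T)=H^0(\sExt^2(Q,T))$. By \eqref{eq:inject}, this means $[\epsilon y]=0$. Thus $\omega$ descends to a nondegenerate form on a subspace of $H^0(W)$.

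It remains to show that $\omega$ vanishes on the tangent space of $S$. After shrinking $S$ and making an \'etale base change, the family $Q$ has a filtration whose factors are structure sheaves of points, given by maps $y_i:S\to Y$. The Kodaira--Spencer classes respect this filtration, and the trace is additive. So, up to a constant, $\omega$ is the sum of the pullbacks by the $y_i$ of a two-form on $X$. These vanish because $Y$ is a curve.
\end{proof}

\begin{lemma}\label{lem:torsion}
Consider torsion sheaves $T$ with fixed Chern character whose largest zero-dimensional subsheaf has length $\nu$, and put $\tau=H\cdot c_1(T)$. They form a family of dimension at most
\[
\nu+\tfrac12c_1(T)^2+\tfrac12\tau^2+\varepsilon,\qquad\text{where }\ \varepsilon=\tfrac12(\lambda-1)\tau^2+c\tau.
\]
For those $T$ which have at most $g\geq1$ generators at the generic point of every curve, one may instead take $\varepsilon=cg\tau$.
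\end{lemma}
\begin{proof}
Write the support cycle as $\sum m_iY_i$ and put $h_i=H\cdot Y_i$. Fix the generic stalks, with invariants $e_i$ as in Lemma \ref{lem:multiple}. Filter $T$ so that the first factor is its zero-dimensional part and the other factors are pure sheaves on the $Y_i$. There are no maps from earlier factors to twists of later ones, so $\Ext^2$ from later factors to earlier ones vanishes. The extensions therefore contribute $\sum_{i<j}m_im_jY_i\cdot Y_j$ to the dimension. The stack of sheaves of length $\nu$ has dimension $\nu$ \cite[Theorem 6.A.1]{HL}.

Curves of degree $h$ move in families of dimension at most $\frac12h^2+ch$. Indeed, fix a smooth very ample curve $A$ proportional to $H$. Restricting successively to $A$ bounds $h^0(L)$ by the sum of $L\cdot A-jA^2+1$ over $0\leq j\leq L\cdot A/A^2$, and $\Pic X$ has fixed dimension. By Lemma \ref{lem:multiple}, the total dimension is at most
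\[
\nu+\tfrac12c_1(T)^2+\tfrac12\sum_i\bigl(h_i^2+e_iK_X\cdot Y_i\bigr)+c\tau.
\]
Choose $c_0>0$ with $K_X\cdot Y\leq c_0H\cdot Y$ for all curves $Y$. If there are at most $g$ generators, then $e_i\leq gm_i$, which gives the second assertion. For the first, use $e_i\leq m_i^2$. We claim that
\[
h_i^2+e_iK_X\cdot Y_i\leq\lambda m_i^2h_i^2+cm_ih_i.
\]
This is clear if $m_i=1$. If $m_i\geq2$ and $h_i\geq2c_0$, the left side is at most $(\frac14+\frac12)m_i^2h_i^2$. If $h_i<2c_0$, use $h_i^2\leq2c_0h_i$ and $K_X\cdot Y_i\leq\lambda h_i^2$. Summing over $i$ finishes the proof.
\end{proof}

\subsection{Bounding discriminants}
For any class $\bw$, write
\[
\ch^{D+sH}(\bw)=\bigl(\rk\bw,\ p(\bw)H+\xi(\bw),\ z(\bw)\bigr),\qquad H\cdot\xi(\bw)=0.
\]
Put $\|\xi\|^2=-\xi^2$, which is positive definite on $H^\perp$, and define
\[
\bD(\bw)=p(\bw)^2-2\rk(\bw)z(\bw)=p(\bw)^2-\rho^2\rk(\bw)^2-2\rk(\bw)\theta_t(\bw).
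\]
By Bogomolov's inequality, $\bD\geq0$ on slope semistable sheaves. Note that $p(\bv)=rt$ and $\|\xi(\bv)\|\leq c$.

\begin{lemma}\label{lem:abel}
Let $G_1,\dots,G_m$ be slope semistable sheaves of ranks $r_j>0$, and put $x_j=|p(G_j)|/r_j$. Suppose that $x_1\geq\dots\geq x_m\geq\rho$ and that $\sum_{j\geq i}\theta_t(G_j)\geq0$ for every $i$. Then
\begin{align*}
\sum_j\bD(G_j)\leq{}&\Bigl(\sum_jr_jx_j\Bigr)^2-\rho^2\Bigl(\sum_jr_j\Bigr)^2-2\sum_j\theta_t(G_j)\\
&-\sum_{i<j}r_ir_j\bigl(x_ix_j-\rho^2+\rho(x_i-x_j)\bigr).
\end{align*}
\end{lemma}
\begin{proof}
The numbers $\bD(G_j)/r_j=r_j(x_j^2-\rho^2)-2\theta_t(G_j)$ are nonnegative. Hence
\[
\sum_j\bD(G_j)\leq\sum_ir_i\sum_{j\geq i}\frac{\bD(G_j)}{r_j}\leq\sum_{i\leq j}r_ir_j(x_j^2-\rho^2)-2\sum_j\theta_t(G_j).
\]
The first sum on the right equals
\[
\Bigl(\sum_jr_jx_j\Bigr)^2-\rho^2\Bigl(\sum_jr_j\Bigr)^2-\sum_{i<j}r_ir_j\bigl(x_ix_j-\rho^2+x_j(x_i-x_j)\bigr),
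\]
and $x_j\geq\rho$.
\end{proof}

\subsection{The main estimate}
We record two consequences of the hypotheses. Condition \eqref{A} gives
\begin{equation}\label{eq:rho}
\rho^2=(t-\sqrt{2\Delta})(t+\sqrt{2\Delta})\geq Ct,\qquad\text{and hence }\rho\geq C.
\end{equation}
Next, the function
\begin{equation}\label{eq:phi}
\varphi(t)=(\lambda+1)\rho-(\lambda-1)t
\end{equation}
vanishes at $t=\kappa\sqrt{2\Delta}$ and has derivative at least $2$. So \eqref{B} gives $\varphi(t)\geq2C$.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
\emph{Step 1: a filtration.} Suppose $E\in\fM_t$ is not a slope stable sheaf. Let $N=\cH^{-1}(E)$, let $T$ be the torsion subsheaf of $\cH^0(E)$, and let $F=\cH^0(E)/T$. Let $\nu$ be the length of the zero-dimensional part of $T$, and put
\begin{gather*}
k=\rk N,\qquad f=\rk F=k+r,\qquad R=k+f,\\
\tau=p(T),\qquad P_N=-p(N),\qquad P_F=p(F).
\end{gather*}
We have $P_N+P_F+\tau=rt$, and (W1) gives $P_N\geq\rho k$ and $P_F\geq\rho f$. Therefore
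\begin{equation}\label{eq:R}
R\leq rt/\rho\leq r\rho/C,\qquad\tau\leq r(t-\rho).
\end{equation}
Take the slope Harder--Narasimhan filtrations of $N$ and $F$. If $E$ is a strictly slope semistable sheaf, take instead a slope Jordan--H\"older filtration with torsion-free factors. We obtain a filtration of $E$ in $\cA_s$ with factors $E_1,\dots,E_l$: first the shifted factors of $N$, then $T$ if it is nonzero, and then the factors of $F$. Let $\bw_i$ be the class of $E_i$. For $E_i\neq T$, put $r_i=|\rk\bw_i|$ and $x_i=|p(\bw_i)|/r_i\geq\rho$.

Each term of the filtration has $\theta_t\leq0$, and the corresponding quotient has $\theta_t\geq0$. Hence Lemma \ref{lem:abel} applies to the factors of $F$, and to the factors of $N$ in reverse order. The preimage in $E$ of the zero-dimensional part of $T$ is also a subobject, so $\theta_t(N)\geq\nu$. In particular $\nu=0$ if $N=0$. Write $\sum'$ for a sum over pairs $i<j$ which both belong to $N$ or both belong to $F$. Since
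\[
\bD(\bv)=(P_N+P_F+\tau)^2-\rho^2(f-k)^2\qquad\text{and}\qquad\bD(T)=\tau^2,
\]
the lemma gives
\begin{equation}\label{eq:gain}
\begin{split}
\tfrac12\Bigl(\bD(\bv)-\sum\bD(\bw_i)\Bigr)-\nu\geq{}&\tau(P_N+P_F)+P_NP_F+\rho^2fk\\
&+\tfrac12{\sum}'r_ir_j\bigl(x_ix_j-\rho^2+\rho|x_i-x_j|\bigr).
\end{split}
\end{equation}

\emph{Step 2: counting parameters.} Fix the classes $\bw_i$ and the number $\nu$; there are countably many choices. Let $\cZ$ be the corresponding locus of objects $E$, taken in $\fU_t$ in case \eqref{A} and in $\fM_t$ in case \eqref{B}. Put $\gamma=-\chi(\bv,\bv)-\dim\cZ$. We will show that $\gamma$ is as large as we like once $C$ is large.

By \eqref{eq:ext2}, a factor $E_i\neq T$ moves in a family of dimension at most $-\chi(\bw_i,\bw_i)+cRr_i^2$. We have $-\chi(T,T)=c_1(T)^2=\tau^2-\|\xi(T)\|^2$. So by Lemma \ref{lem:torsion}, $T$ moves in a family of dimension at most
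\[
-\chi(T,T)+\tfrac12\|\xi(T)\|^2+\nu+\varepsilon.
\]
For $i<j$, the groups $\Ext^m(E_j,E_i)$ vanish unless $0\leq m\leq2$. The group $\Ext^2(E_j,E_i)$ is bounded by \eqref{eq:ext2} if both factors belong to $N$ or both belong to $F$. Otherwise it vanishes: either it is an $\Ext^3$ of sheaves, or it is dual to $\Hom(T,E_j\otimes K_X)=0$. Thus, if $E_{<j}$ denotes the term of the filtration preceding $E_j$, the stack of extensions of $E_j$ by $E_{<j}$ has dimension
\[
\ext^1(E_j,E_{<j})-\hom(E_j,E_{<j})\leq\sum_{i<j}\bigl(-\chi(\bw_j,\bw_i)+\ext^2(E_j,E_i)\bigr).
\]
Forgetting the filtration is a representable morphism, so the dimension of $\cZ$ is at most the sum of all these contributions. We conclude that
\begin{equation}\label{eq:count}
\gamma\geq-\sum_{i<j}\chi(\bw_i,\bw_j)-\tfrac12\|\xi(T)\|^2-\nu-\varepsilon-cR^3.
\end{equation}

\emph{Step 3: Riemann--Roch.} We have
\[
-\chi(\bw,\bw')=\langle\bw,\bw'\rangle+\tfrac12K_X\cdot\bigl(\rk(\bw)c_1(\bw')-\rk(\bw')c_1(\bw)\bigr)-\rk(\bw)\rk(\bw')\chi(\OO_X),
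\]
where $\langle\ ,\ \rangle$ is the symmetric form with $\langle\bw,\bw\rangle=\bD(\bw)-\|\xi(\bw)\|^2$. In the middle term we may replace $c_1$ by $pH+\xi$. Also
\[
\sum_{i<j}\langle\bw_i,\bw_j\rangle=\tfrac12\Bigl(\bD(\bv)-\sum\bD(\bw_i)\Bigr)+\tfrac12\sum\|\xi(\bw_i)\|^2-\tfrac12\|\xi(\bv)\|^2.
\]
The terms involving $K_X\cdot\xi$ are at least $-cR\sum\|\xi(\bw_i)\|$. For each of the at most $R$ factors other than $T$, we have $\frac12\|\xi\|^2-cR\|\xi\|\geq-\frac12c^2R^2$. For $T$, the quadratic term cancels the one in \eqref{eq:count}, and $\|\xi(T)\|\leq c\tau$ because $c_1(T)$ is effective and $H$ is ample. The terms involving $K_X\cdot H$ are bounded in absolute value by $c$ times
\[
\sum_{i<j}|\rk(\bw_i)p(\bw_j)-\rk(\bw_j)p(\bw_i)|={\sum}'r_ir_j|x_i-x_j|+kP_F+fP_N+R\tau.
\]
Here $kP_F+fP_N\leq2P_NP_F/\rho$. Since $\rho\geq C$ is large, the first three summands are absorbed by the right side of \eqref{eq:gain}. Using $P_N+P_F\geq\rho R$, we arrive at
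\begin{equation}\label{eq:final}
\gamma\geq\bigl(\tau R(\rho-c)-\varepsilon\bigr)+\rho^2fk+\tfrac12{\sum}'r_ir_j(x_ix_j-\rho^2)-cR^3.
\end{equation}

\emph{Step 4: conclusion.} The first bracket in \eqref{eq:final} is at least $C\tau/2$. Indeed, in case \eqref{A} the generic stalks of $T$ are direct summands of those of $\cH^0(E)$, so they have at most $2rt/\rho\leq2r\rho/C$ generators. We may then take $\varepsilon=c\rho\tau/C$. In case \eqref{B}, the bound on $\tau$ in \eqref{eq:R} shows that the bracket is at least
\[
\tau\bigl(r(\rho-c)-\tfrac12(\lambda-1)r(t-\rho)-c\bigr)\geq\tau\bigl(\tfrac12r\varphi(t)-c\bigr)\geq\tau(C-c).
\]

If $k>0$, then $R^2\leq cfk$. By \eqref{eq:R} we get $cR^3\leq\frac12\rho^2fk$, so $\gamma\geq\frac12\rho^2$. If $k=0$ and $\tau>0$, then $R=r$ and $\tau\geq1/c$, so $\gamma\geq C/c-c$. Finally suppose $k=\tau=0$. Then $E$ is a torsion-free sheaf, $l\geq2$ and $r\geq2$. We have $x_1\geq t$ and $x_l\geq\rho$, so
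\[
2\gamma+c\geq\rho(t-\rho)=\frac{2\Delta\rho}{t+\rho}\geq\min\{\tfrac23\Delta,\rho^2\}.
\]
In every case $\gamma$ is large. This proves the dimension bound.

By Lemma \ref{lem:deform}, every component of the stack in question has dimension at least $\delta$, so the slope stable sheaves are dense in it. By Theorem \ref{thm:OG}, the stack is irreducible of dimension $\delta$ and regular in codimension one. It is a local complete intersection by Lemma \ref{lem:deform}, and hence normal.
\end{proof}

\section{Walls, base loci and models}\label{sec:base}

We return to the original normalization $H^2=d$. The general form of our result is as follows.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $X,H,D,r$ and $\Lambda$, with the following properties. Assume $\Delta\geq C$ if $r\geq2$, and let $t$ be rational.
\begin{enumerate}
\item If $t\geq\sqrt{2\Delta}+C$, then $\ell_t$ is big on $M(\bv)$. A sheaf $E\in\fG$ lies over its stable base locus if and only if $E$ is not $\sigma_t$-semistable.
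\item If $t\geq\kappa\sqrt{2\Delta}+C$, then $\fM_t$ is an irreducible normal local complete intersection of dimension $\delta$. Its moduli space $M_t$ is a normal projective variety birational to $M(\bv)$, and
\[
M_t\cong\Proj\bigoplus_{k\geq0}H^0(M(\bv),k\ell_t).
\]
\end{enumerate}
\end{theorem}

Part (1) contains Theorem \ref{thm:introBase}. We take $C$ large enough for Theorem \ref{thm:normal} and will increase it finitely many times. Since $\fG=\fM_t$ for $t\gg0$, the stack $\fG$ is irreducible and normal.

\subsection{Elementary modifications}
Consider families of complexes of class $\bv$ over the local ring of a smooth curve at a closed point. Let $\pi$ be a uniformizer and let $i$ be the inclusion of the central fiber. An exact triangle $\cE_1\to\cE\to i_*G$ identifies the generic fibers of $\cE_1$ and $\cE$, and hence those of their determinant bundles. Since $\chi(u_t\cdot G)=\theta_t(G)$, a nonzero generic section $\psi$ of $k\ell_t$ satisfies
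\begin{equation}\label{eq:order}
\ord_\cE\psi=\ord_{\cE_1}\psi-k\theta_t(G).
\end{equation}
As $\theta_t(\bv)=0$, rescaling an identification of generic fibers by a power of $\pi$ does not affect orders. The next two lemmas are versions of the Hilbert--Mumford argument and of Langton's procedure \cite{Langton}.

\begin{lemma}\label{lem:vanish}
Let $E\in\fM_{t_0}$, and let $0\to A\to E\to G\to0$ be an exact sequence in $\cP_{t_0}$ with $\theta_t(A)>0$. Any section of $k\ell_t$ on an open substack of $\fM_{t_0}$ containing $A\oplus G$ vanishes at $E$.
\end{lemma}
\begin{proof}
Multiplying the extension class by $\pi$ gives a family $\cE$ with central fiber $A\oplus G$. Multiplication by $\pi$ on $A$ gives a map from the constant family $E$ to $\cE$ with cone $i_*A$. If the section were nonzero at $E$, then by \eqref{eq:order} it would have order $-k\theta_t(A)<0$ on $\cE$.
\end{proof}

\begin{lemma}\label{lem:langton}
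Let $\cE$ and $\cE'$ be families with the same generic fiber, whose central fibers $E$ and $E'$ lie in $\cA_s$. If $E'$ is $\sigma_t$-semistable, then $\ord_\cE\psi\geq\ord_{\cE'}\psi$ for every nonzero generic section $\psi$ of $k\ell_t$.
\end{lemma}
\begin{proof}
After rescaling, the identification and its inverse extend to maps $a:\cE'\to\cE$ and $b:\cE\to\cE'$ with $ba=\pi^m$. The $\Hom$ modules between these families are torsion-free, because their central fibers have no negative $\Ext$ groups. We induct on $m$. If $m=0$, then $a$ is an isomorphism.

Otherwise let $a_0:E'\to E$ be the central fiber of $a$, and let $G$ be its cokernel in $\cA_s$. Then $\theta_t(G)=\theta_t(\ker a_0)\leq0$. Define $\cE_1$ by the triangle $\cE_1\to\cE\to i_*G$. Its central fiber $E_1$ is an extension of $\operatorname{im}a_0$ by $G$, and the image of $E_1\to E$ is $\operatorname{im}a_0$. The map $a$ lifts to $a_1:\cE'\to\cE_1$. The composite $\cE_1\to\cE\to\cE'$ vanishes on the central fiber, so it equals $\pi b_1$ with $b_1a_1=\pi^{m-1}$. By \eqref{eq:order} and induction, $\ord_\cE\psi\geq\ord_{\cE_1}\psi\geq\ord_{\cE'}\psi$.
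\end{proof}

\begin{corollary}\label{cor:extend}
If $\fG\cap\fM_t$ is nonempty, then the restriction to it of any section of $k\ell_t$ on $\fM_t$ extends to $\fG$.
\end{corollary}
\begin{proof}
Otherwise, by normality of $\fG$, the section has a pole along a germ of a curve in $\fG$ whose generic point lies in $\fM_t$. After a finite base change, semistable reduction gives a family in $\fM_t$ with the same generic fiber. The section is regular on that family, contradicting Lemma \ref{lem:langton}.
\end{proof}

\subsection{Base loci}

\begin{proposition}\label{prop:base}
Assume \eqref{A}. A sheaf $E\in\fG$ lies over the stable base locus of $\ell_t$ if and only if it is not $\sigma_t$-semistable.
\end{proposition}
\begin{proof}
If $E$ is $\sigma_t$-semistable, Theorem \ref{thm:ample} provides a section of some $k\ell_t$ on $\fM_t$ which is nonzero at $E$. By Corollary \ref{cor:extend} it gives a section on $\fG$, and hence on $M(\bv)$.

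Suppose $E$ is not $\sigma_t$-semistable, and let $t_0>t$ be the first wall at which it is destabilized. By (W2), (W3) and the linearity of \eqref{eq:theta}, there is an exact sequence
\[
0\to A\to E\to G\to0
\]
in $\cP_{t_0}$ with $\theta_t(A)>0$. Let $(s_0,0)$ and $\rho_0$ be the center and radius of this wall. The cohomology sequence shows that $A$ is a torsion-free sheaf and that $\cH^0(G)$ is a quotient of $E$. By (W1),
\[
d\rho_0\rk A\leq H\cdot\ch_1^{D+s_0H}(A)\leq H\cdot\ch_1^{D+s_0H}(E)=drt_0.
\]
Outside a finite set, the fibers of $\cH^0(A\oplus G)$ thus have dimension at most $\rk A+r\leq2rt_0/\rho_0$. So $A\oplus G$ lies in $\fU_{t_0}$.

By Theorem \ref{thm:normal}, the stack $\fU_{t_0}$ is normal and the complement of $\fG\cap\fU_{t_0}$ in it has codimension at least $2$. Every section of $k\ell_t$ on $\fG$ therefore extends from this intersection to $\fU_{t_0}$. It vanishes at $E$ by Lemma \ref{lem:vanish}.
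\end{proof}

\subsection{Existence of semistable sheaves}
We first treat Hilbert schemes, allowing $n=0$. In rank one, a nonzero proper subobject $A\subset E$ in $\cP_t$ has $0<H\cdot\ch_1^{D+sH}(A)<dt$. The derivative of $\theta_t(A)$ with respect to $t$ is $H\cdot\ch_1^{D+sH}(A)-dt\rk A$, which is then nonzero. Consequently a strictly $\sigma_t$-semistable object of rank one is unstable on at least one side of $t$.

\begin{proposition}\label{prop:codim2}
Let $\bv=(1,0,-n)$ and assume \eqref{A} with $C$ sufficiently large. The locus of $Z\in X^{[n]}$ such that $I_Z$ is not $\sigma_t$-stable has codimension at least $2$.
\end{proposition}
\begin{proof}
By Riemann--Roch, there is an integer $m\leq\sqrt{2n/d}+c$ such that $L=mH$ is very ample and $h^0(L)\geq n+2$. Let $\Sigma\subset X^{[n]}$ be the closed locus of schemes which fail to impose independent conditions on $L$. The determinant of the evaluation map shows that the base locus of $L^{[n]}-\frac12B$ is contained in $\Sigma$. For $t'$ near $t$, formula \eqref{eq:class} expresses $\ell_{t'}$ as the sum of this divisor and the semiample class induced by an ample $\Q$-divisor on $X$. By Proposition \ref{prop:base}, $I_Z$ is $\sigma_{t'}$-semistable for all such $t'$ if $Z\notin\Sigma$. It is therefore $\sigma_t$-stable.

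It remains to bound $\Sigma$, and we may assume $n\geq2$. A general point of the irreducible divisor $B$ is not in $\Sigma$. A reduced scheme in $\Sigma$ contains a point $x_j$ in the span of other points $x_1,\dots,x_{j-1}$, with $j\leq n$. The codimension of $X$ in the embedding by $L$ is at least $n-1$. By the general position theorem, the span of $j-1$ general points of $X$ contains no further point of $X$. Hence $(x_1,\dots,x_{j-1})$ lies in a proper closed subset of $X^{j-1}$, and $x_j$ lies on a hyperplane section containing these points. Such schemes form a family of dimension at most $2n-2$.
\end{proof}

\begin{proposition}\label{prop:big}
In any rank, \eqref{A} with $C$ sufficiently large implies that $\ell_t$ is big on $M(\bv)$.
\end{proposition}
\begin{proof}
It is enough to find a constant $C_1$, large enough for the preceding results, and a value $t'$ with $C_1\leq t'-\sqrt{2\Delta}\leq C_1+c$ such that $\fU_{t'}$ is nonempty. Then $\fU_{t'}$ contains slope stable sheaves, so $\ell_{t'}$ is effective by Proposition \ref{prop:base}. For $C>C_1+c$, the class $\ell_t$ is a positive combination of $\ell_{t'}$ and an ample class.

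For $r=1$, use Proposition \ref{prop:codim2}. For $r\geq2$, fix a line bundle $L_1$ with slope different from $\mu$, and put $L_2=\Lambda\otimes L_1^{1-r}$. Write
\[
\bv=(r-1)\bw_1+\bw_2,\qquad\bw_i=\ch L_i-(0,0,n_i),\qquad n_i\in\Z.
\]
As $n_1$ varies, the solutions $t'$ of $\theta_{t'}(\bw_1)=0$ form an arithmetic progression whose difference is independent of $\Delta$, by \eqref{eq:theta}. Choose one in the required interval. Then $\theta_{t'}(\bw_2)=0$ as well.

Let $\rho'$ be the radius at $t'$. The point $\sigma_{t'}$ is also the top of the numerical wall for $\bw_i$ with parameter $t_i=t'+\mu_{H,D}(L_i)-\mu$, and the discriminant $\Delta_i$ of $\bw_i$ satisfies $2\Delta_i=t_i^2-\rho'^2$. With $C_1$ fixed and $\Delta$ large, we have $\Delta_i=\Delta+O(\sqrt\Delta)$, so $n_i\geq0$. Furthermore
\[
t_i-\sqrt{2\Delta_i}\geq\frac{\rho'^2}{2t_i}\geq\frac{\rho'^2}{4t'}\geq\frac{C_1}4.
\]
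Choose $C_1$ so large that Proposition \ref{prop:codim2} applies to both $\bw_i$. For general $Z_i\in X^{[n_i]}$, the sheaf $(I_{Z_1}\otimes L_1)^{\oplus(r-1)}\oplus(I_{Z_2}\otimes L_2)$ then lies in $\fU_{t'}$.
\end{proof}

\subsection{Birational models}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Propositions \ref{prop:base} and \ref{prop:big}. It implies that $\fG\cap\fM_t$ is nonempty. Under \eqref{B}, Theorem \ref{thm:normal} gives the assertions about $\fM_t$, and the good moduli space of a normal irreducible stack is normal and irreducible. The same theorem shows that sections of $k\ell_t$ on $\fG\cap\fM_t$ extend to $\fM_t$. Together with Corollary \ref{cor:extend}, this gives
\[
H^0(M(\bv),k\ell_t)=H^0(\fG,k\ell_t)=H^0(\fM_t,k\ell_t)=H^0(M_t,k\ell_t),
\]
compatibly with multiplication. Now apply Theorem \ref{thm:ample}. The map $M(\bv)\dashrightarrow M_t$ is birational because $\ell_t$ is big.
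\end{proof}

For $\bv=(1,0,-n)$, call $t$ a \emph{wall} if $\fM_t$ contains a strictly semistable object. The next result completes the proof of Theorem \ref{thm:introMMP}.

\begin{corollary}\label{cor:flips}
Let $\bv=(1,0,-n)$ and assume \eqref{B}.
\begin{enumerate}
\item If $t$ is not a wall, then $M_t$ is a locally factorial local complete intersection, isomorphic to $X^{[n]}$ in codimension one.
\item If $t$ is a wall and $t_-<t<t_+$ are close to $t$, then the maps
\[
M_{t_+}\longrightarrow M_t\longleftarrow M_{t_-}
\]
are small contractions and are not isomorphisms. Over $M_t$, the class $\ell_{t_-}$ is antiample on $M_{t_+}$ and ample on $M_{t_-}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Increase $C$ so that the previous results also apply to $t_-$. Let $U$ be the locus of $\sigma_t$-stable ideal sheaves. By Theorem \ref{thm:normal} and Proposition \ref{prop:codim2}, its complement has codimension at least $2$ in $X^{[n]}$, in $\fM_t$ and in $\fM_{t_\pm}$.

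In (1), $\fM_t$ is a $\mathbb G_m$-gerbe over $M_t$. So $M_t$ is a local complete intersection which is smooth in codimension three, and it is locally factorial by \cite[XI, Corollaire 3.14]{SGA2}.

In (2), both maps are isomorphisms over $U$, so they are small and surjective. The class $\ell_t$ comes from $M_t$ and is a convex combination of $\ell_{t_+}$ and $\ell_{t_-}$. The statement about ampleness follows from Theorem \ref{thm:ample}. By surjectivity, some $E\in\fM_{t_+}$ is strictly $\sigma_t$-semistable. A nonzero proper subobject $A\subset E$ in $\cP_t$ has $\theta_{t_+}(A)<0$, so $\theta_{t_-}(A)>0$. Sections of $k\ell_{t_-}$ extend from $U$ to $\fM_t$, so they vanish at $E$ by Lemma \ref{lem:vanish}. Hence $\ell_{t_-}$ is not ample on $M_{t_+}$. If either map were an isomorphism, then $\ell_{t_-}$ would be $\Q$-Cartier on $M_t$. The other map would be an isomorphism too, and $\ell_{t_-}$ would be ample on $M_{t_+}$, a contradiction.
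\end{proof}

\section{Picard rank one examples}\label{sec:examples}

In this section $\Pic X=\Z H$, $D=0$ and $\bv=(1,0,-n)$. Thus $s=-t$ and $\rho^2=t^2-2n/d$. Let $aH$ be the smallest effective class and fix $Y\in|aH|$. The curve $Y$ is integral.

\subsection{Picard rank one in general}
We first construct walls. Assume \eqref{A}, and suppose that
\[
b:=ad\left(t-\tfrac a2\right)\in\Z,\qquad m:=\left\lfloor\frac{t-\rho}a\right\rfloor\geq1.
\]
The second condition is equivalent to $t\leq\frac n{ad}+\frac a2$. Put
\[
t'=t-ma\geq\rho,\qquad w=n-\sum_{i=0}^{m-1}(b-ia^2d)=\frac d2(t'^2-\rho^2).
\]
Then $w$ is a nonnegative integer.

\begin{lemma}\label{lem:walls}
There is a $\sigma_t$-semistable ideal sheaf $I_Z$ whose Jordan--H\"older factors are $Q=I_W(-mY)$, for a general $W\in X^{[w]}$, and line bundles $T_0,\dots,T_{m-1}$ of degree $-b$ on $Y$. If $p_a(Y)\geq1$, the $T_i$ may be chosen pairwise nonisomorphic.
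\end{lemma}
\begin{proof}
A line bundle $T$ of degree $-b$ on $Y$ has $\theta_t(T)=-b-\frac12a^2d+tad=0$. It is stable for $\alpha\gg0$, and its walls are semicircles centered at $(s,0)$. Along an actual wall of radius $\alpha$, the destabilizing subobject is a sheaf of positive rank and slope at least $s+\alpha$. The sheaf $\cH^{-1}$ of the quotient has the same rank and slope at most $s-\alpha$. Comparing degrees gives $2\alpha\leq a$. Since $\rho\geq C$ is large, $T$ is $\sigma_t$-stable.

Tensoring by $\OO_X(mY)$ takes $\sigma_t$ to the top of the numerical wall for $X^{[w]}$ with parameter $t'$. We have
\[
t'-\sqrt{2w/d}=\frac{\rho^2}{t'+\sqrt{2w/d}}\geq\frac{\rho^2}{t+\sqrt{2n/d}}=t-\sqrt{2n/d}\geq C.
\]
By Proposition \ref{prop:codim2}, $Q$ is $\sigma_t$-stable with $\theta_t(Q)=0$ for a general $W$, which we take disjoint from $Y$.

Choose general reduced divisors $Z_1,\dots,Z_m$ in the smooth locus of $Y$, where $\deg Z_j=a^2d$ for $j<m$ and $\deg Z_m=b-(m-1)a^2d=ad(t'+\frac a2)>0$. Let $Z$ be the union of $W$ with a curvilinear scheme of length $j$ transverse to $Y$ at each point of each $Z_j$. It has length $n$. The filtration of $I_Z$ by the subsheaves $I_Z\cap\OO_X(-iY)$, for $0\leq i\leq m$, has factors $Q$ and
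\[
T_i=\OO_Y\Bigl(-iY-\sum_{j>i}Z_j\Bigr),\qquad0\leq i<m.
\]
Each $T_i$ has degree $-b$. If $p_a(Y)\geq1$, distinct smooth points of $Y$ are not linearly equivalent, so the $T_i$ are distinct for general $Z_j$.
\end{proof}

In particular, Corollary \ref{cor:flips} produces at least $n-O(\sqrt n)$ successive flips of $X^{[n]}$. The largest value $t=\frac n{ad}+\frac a2$ in the lemma is the Gieseker wall found in \cite{BHL}. We now show that the same walls give excess components below the threshold.

\begin{proof}[Proof of Theorem \ref{thm:introFail}]
Here $\lambda=k/a>1$ and $p_a(Y)-1=\frac12a^2d(\lambda+1)$. The upper bound on $t$ gives $\varphi(t)\leq-a$, with $\varphi$ as in \eqref{eq:phi}. Equivalently,
\begin{equation}\label{eq:below}
(\lambda+1)(t-\rho)\geq2t+a.
\end{equation}
So $m\geq1$ when $C$ is large, and Lemma \ref{lem:walls} applies. Take the $T_i$ pairwise nonisomorphic.

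Let $M^\circ\subset M_{t_-}$ be the closure of the locus of ideal sheaves. By Proposition \ref{prop:codim2}, it is a component of dimension $2n$ birational to $X^{[n]}$. Let $\Phi$ be the fiber of $M_{t_-}\to M_t$ over the class of $I_Z$. The image of $M^\circ$ is closed and contains the classes of general ideal sheaves, so it contains that of $I_Z$. Hence $\Phi$ meets $M^\circ$.

\emph{The fiber $\Phi$ is connected.} We have $\theta_{t_-}(T_i)<0$ and $\theta_{t_-}(Q)=-\sum\theta_{t_-}(T_i)$. By (W3), an object $E$ with these Jordan--H\"older factors is $\sigma_{t_-}$-semistable exactly when no proper subobject in $\cP_t$ has $Q$ as a factor. Equivalently, no $T_i$ is a quotient of $E$. Such an object is an extension
\begin{equation}\label{eq:ext}
0\to V\to E\to Q\to0,
\end{equation}
where $V$ has Jordan--H\"older factors $T_0,\dots,T_{m-1}$.

We have $\Hom(Q,T_i)=0$ by stability and $\Ext^2(Q,T_i)=0$ by Serre duality, while
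\begin{equation}\label{eq:extQT}
\ext^1(Q,T_i)=b-ma^2d+p_a(Y)-1>0.
\end{equation}
There is at most one surjection $V\to T_i$ up to scale, and it induces a surjection $\Ext^1(Q,V)\to\Ext^1(Q,T_i)$. The extension \eqref{eq:ext} is semistable exactly when its class avoids the kernels of these maps. So every $V$ has semistable extensions. The Rees construction deforms any $V$ to $\bigoplus T_i$ over $\mathbb A^1$, and the groups $\Ext^1(Q,-)$ form a vector bundle over this line. The semistable locus in its total space is open, hence irreducible. Thus every point of $\Phi$ lies in an irreducible subset of $\Phi$ containing the semistable extensions of $Q$ by $\bigoplus T_i$. This proves connectedness.

\emph{The fiber $\Phi$ meets a larger component.} Consider all extensions \eqref{eq:ext} in which $V$ is a vector bundle of rank $m$ and degree $-mb$ on $Y$, and $Q=I_{W'}(-mY)$ with $W'\in X^{[w]}$. Since $\Ext^2(Q,V)=0$, they form a smooth stack of dimension
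\[
m^2(p_a(Y)-1)+(2w-1)+m\bigl(b-ma^2d+p_a(Y)-1\bigr).
\]
The sheaf $E$ determines the extension, because $V$ is its torsion subsheaf. Using $2n-2w=2mb-m(m-1)a^2d$, we find that this dimension exceeds $2n-1$ by
\[
m\bigl((m+1)(p_a(Y)-1)-b-a^2d\bigr)=\tfrac12mad\bigl((\lambda+1)(m+1)a-2t-a\bigr).
\]
This is positive by \eqref{eq:below}, since $(m+1)a>t-\rho$. Semistability is open, and all objects of $\fM_{t_-}$ are stable. So $M_{t_-}$ has dimension greater than $2n$ at the semistable extensions of $Q$ by $\bigoplus T_i$.

\emph{A new divisor.} Let $M'$ be the union of the components of $M_{t_-}$ other than $M^\circ$. The connected set $\Phi$ meets both $M^\circ$ and $M'$, so there is a point in $M^\circ\cap M'$. By Lemma \ref{lem:deform}, the completed local ring there is a quotient of a regular local ring of some dimension $2n+j$ by $j$ equations. Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA2} says that its spectrum cannot be disconnected by removing a closed subset of dimension less than $2n-1$. Therefore $M^\circ\cap M'$ has dimension $2n-1$.

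This intersection contains no ideal sheaves, since $M_{t_-}$ is smooth at those points. On the other hand, by Proposition \ref{prop:codim2} the generic point of every prime divisor of $X^{[n]}$ maps into the open locus of ideal sheaves. A divisor on the normalization of $M^\circ$ lying over $M^\circ\cap M'$ is thus exceptional over $X^{[n]}$. Steps of a minimal model program extract no divisors, and neither does the map to the ample model of a big divisor \cite[\S1]{HK}.
\end{proof}

\subsection{Surfaces in $\PP^3$}
Let $X\subset\PP^3$ be a very general surface of degree $d\geq4$. By the Noether--Lefschetz theorem, $\Pic X=\Z H$. We have $a=1$ and $\lambda=\max\{1,d-4\}$, and
\[
\ell_t=\left(t+\frac{d-4}2\right)H^{[n]}-\frac12B.
\]

\begin{corollary}
Let $X\subset\PP^3$ be very general of degree $d\geq4$. Wall-crossing computes the stable base locus of $\ell_t$ for $t\geq\sqrt{2n/d}+C$. If $d=4$ or $5$, it computes the ample models in the same range. If $d\geq6$, it computes the ample models for
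\[
t\geq\frac{d-3}{2\sqrt{d-4}}\sqrt{\frac{2n}d}+C,
\]
and for $n\gg0$ it fails to do so in a chamber at bounded distance below this value.
\end{corollary}

For a sextic, the walls in the slice end at $t=\sqrt{n/3}$, while the correspondence with the minimal model program first breaks down at $t=\sqrt{3n/8}+O(1)$.

\end{document}
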